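\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\so}{\mathcal S_0}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\ka}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\tv}{\tilde v}
\newcommand{\pa}{\partial}
\newcommand{\spd}[2]{\langle #1,#2\rangle}
\newcommand{\nnorm}[1]{|\mspace{-2mu}|\mspace{-2mu}|#1|\mspace{-2mu}|\mspace{-2mu}|}
\DeclareMathOperator{\graph}{graph}

\begin{document}

\title[Prescribed $H_k$-curvature in Lorentzian manifolds]
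{Scalar curvature and higher order mean curvatures of closed hypersurfaces in Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in a globally hyperbolic Lorentzian manifold, barriers yield a closed hypersurface of prescribed scalar curvature without the help of a convex function. For the curvatures $H_k$, $3\le k\le n$, we prove existence when a convex function is available, and we show that existence can fail otherwise. The curvature estimate holds for all $k$ and $n$, with a right-hand side depending on the normal, and it is also valid in Euclidean space.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $N$ be a smooth globally hyperbolic Lorentzian manifold of dimension $n+1\ge3$ with a compact connected Cauchy hypersurface $\so$. Denote by $H_k$ the $k$-th elementary symmetric polynomial of the principal curvatures of a spacelike hypersurface $M$, taken with respect to the past directed normal $\nu$. The scalar curvature of $M$ equals
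\begin{equation}
R=-2H_2+\bar R+2\bar R_{\alpha\beta}\nu^\alpha\nu^\beta .
\end{equation}
Prescribing $R$ is therefore the case $k=2$ of the problem
\begin{equation}\label{eq}
F_{|_M}=f(x,\nu),\qquad F=H_k,\quad 2\le k\le n.
\end{equation}

For $k=2$, closed solutions were found by Gerhardt \cite{G2}, and Enz \cite[Theorem 0.2]{E} obtained them as limits of a curvature flow. Both authors need a pair of barriers and a strictly convex function on the region between them. For the Gaussian curvature, $k=n$, see \cite{G1,G3}, where a convex function is required as well. We know of no such theorem for $3\le k\le n-1$. We shall remove the convex function when $k=2$, prove existence for every $k$, and show that $k=2$ is the only case of \eqref{eq} in which the convex function can be omitted.

The setting is that of \cite{E}. Let $M_i=\graph u_i$, $i=1,2$, be spacelike graphs over $\so$ of class $C^2$ with $u_1<u_2$, and let $\Omega$ be the open region between them. The function $f=f(x,\nu)$ is of class $C^{4,\alpha}$ and satisfies
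\begin{equation}\label{growth}
f\ge c_1>0,\qquad \nnorm{f_\beta}\le c_2(1+\nnorm\nu^k),\qquad
\nnorm{f_{\nu^\beta}}\le c_3(1+\nnorm\nu^{k-1})
\end{equation}
for $x\in\bar\Omega$ and past directed unit timelike vectors $\nu$. Here $\nnorm\cdot$ is the Riemannian reference metric of Section~\ref{S1}. For $k=2$ these are the conditions (0.5)--(0.7) of \cite{E}.

A hypersurface is \emph{admissible} at a point if its principal curvatures there lie in the cone $\Gamma_k=\{H_1>0,\dots,H_k>0\}$. We call $M_2$ an \emph{upper barrier} if it is admissible and $F\ge f$ on it. We call $M_1$ a \emph{lower barrier} if $F\le f$ at those points, if any, where it is admissible. A function $\chi\in C^2(\bar\Omega)$ is \emph{strictly $k$-convex} if the restriction of its Hessian to each spacelike hyperplane has its eigenvalues in $\Gamma_k$. Strictly convex functions have this property for every $k$.

Our main result is the following.

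\begin{thm}\label{main}
Let $2\le k\le n$, let $f$ satisfy \eqref{growth}, and let $M_1$ and $M_2$ be a lower and an upper barrier for $(H_k,f)$. Assume that
\begin{enumerate}
\item[(i)] $k=2$, or
\item[(ii)] there is a strictly $k$-convex function $\chi\in C^2(\bar\Omega)$.
\end{enumerate}
Then \eqref{eq} has an admissible solution $M\subset\bar\Omega$ which is a graph over $\so$ of class $C^{6,\alpha}$.
\end{thm}

In particular, the scalar curvature can be prescribed in regions that contain a closed geodesic, where no strictly convex function exists. For the other values of $k$ the barriers do not suffice.

\begin{thm}\label{counter}
For all $3\le k\le n$ there are a manifold $N$ as above, a constant $f>0$ and smooth barriers $M_1,M_2$ for $(H_k,f)$ such that no admissible $C^2$-graph in $\bar\Omega$ solves \eqref{eq}.
\end{thm}

The main difficulty is the curvature estimate. Even in $\R^{n+1}$, whether it holds for a general $f(x,\nu)$ is a question of Guan, Li and Li \cite[Remark 3.5]{GLL}. It was answered for $k=2$ and for convex solutions by Guan, Ren and Wang \cite{GRW}, for $k=n-1$ and $k=n-2$ by Ren and Wang \cite{RW1,RW2}, and recently for $k\ge n/2$ by Yan \cite{Yan} and, independently, for $k>n/2$ by Yang \cite{Yang}. To our knowledge the range $3\le k<n/2$ was open. Our proof settles it too.

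\begin{thm}\label{euclid}
Let $2\le k\le n$, and let $M\subset\R^{n+1}$ be a closed, star-shaped, admissible $C^4$-hypersurface with outer normal $\nu$ and $H_k=f(X,\nu)$. Suppose that, along $M$, we have $|X|\le c_0$, $\spd X\nu\ge c_0^{-1}$, $f\ge c_0^{-1}$, and that $f$ and its first and second derivatives are bounded by $c_0$. Then the principal curvatures of $M$ are bounded by a constant depending only on $n$, $k$ and $c_0$.
\end{thm}

\begin{rem}
The proofs in \cite{Yan,Yang} rest on concavity inequalities that give the required bound only if $n\le2k$. We use such an inequality only where the $k$-th largest principal curvature is small compared with the mean curvature $H$, and there it holds in all dimensions (Lemma~\ref{concave}). Its closest relatives are the inequality of Shankar and Yuan \cite{SY} for $k=2$ and that of R.~Zhang for semiconvex solutions, described in \cite{Yang}. The device of writing a level set of $H_k$ as a graph also occurs in \cite{Yan}. The remaining points are excluded by a Liouville theorem for blow-up limits (Proposition~\ref{liouville}). Blow-up and a different Liouville theorem were used for gradient estimates by Dinew and Ko{\l}odziej \cite{DK}.

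For $k=2$ we follow the scheme of \cite{SY}, which combines the doubling method of Qiu \cite{Q}, cf.\ \cite{GQ}, with twice differentiability almost everywhere, cf.\ \cite{CT}. Interior estimates for constant scalar curvature in $\R^{n+1}$ are due to Qiu and Yan \cite{QY}; we do not use them. Our existence proof is elliptic, and we make no assertion about the flow in \cite{E}.
\end{rem}

\section{Notations and preliminary results}\label{S1}

We use the conventions of \cite{G2,G3}. Thus $N=I\times\so$ with metric
\begin{equation}
d\bar s^2=e^{2\psi}\{-(dx^0)^2+\sigma_{ij}(x^0,x)\,dx^idx^j\},
\end{equation}
where $x^0$ increases towards the future. Changing the minus sign to a plus sign gives the reference metric. For a spacelike $M=\graph u$ put $\tv=(1-\sigma^{ij}u_iu_j)^{-1/2}$. The covariant components of the normal are
\begin{equation}\label{normal}
(\nu_\alpha)=\Theta\,(1,-u_i),\qquad \Theta=\spd{\pa_0}\nu=e^\psi\tv .
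\end{equation}
The equations of Gau{\ss}, Weingarten and Codazzi are
\begin{equation}\label{gwc}
x_{ij}=h_{ij}\nu,\qquad \nu_i=h_i^px_p,\qquad
h_{ij;p}-h_{ip;j}=\bar R(\nu,x_i,x_j,x_p).
\end{equation}
We write $A=(h^i_j)$, $\nabla$ for the connection of $M$, and $Y^\top$ for the tangential part of a vector $Y$. In local coordinates
\begin{equation}\label{hij}
h_{ij}=-\Theta\,\{D_iD_ju+\beta_{ij}(x,u,Du)\}
\end{equation}
with smooth functions $\beta_{ij}$. This gives the following comparison principle.

\begin{rem}\label{compare}
Let $M$ touch $M'$ from the past. Then $h_{ij}\ge h'_{ij}$ at the point of contact. If $M'$ is admissible there, then so is $M$, and $F_{|_M}\ge F_{|_{M'}}$ at that point.
\end{rem}

We fix a finite atlas of $\so$ with relatively compact charts. Balls $B_r(x)$, partial derivatives $D$ and affine functions refer to these charts, and every ball is assumed to lie in one of them. Points of a graph are identified with their projections. The letters $c,C$ denote positive constants that may change from line to line, and $t^+=\max(t,0)$.

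\section{Curvature functions}

In this section constants depend only on $n$ and $k$. For $F=H_k$ let $F_i$ and $F_{ij}$ be the partial derivatives with respect to the $\ka_i$, and put
\begin{equation}
H=H_1,\qquad \cF=\sum_iF_i=(n-k+1)H_{k-1},\qquad Q=\sum_iF_i\ka_i^2 .
\end{equation}
The vector obtained from $\ka$ by deleting $\ka_i$ is denoted by $(\ka|i)$. Thus $F_i=H_{k-1}(\ka|i)$, $F_{ii}=0$, and $F_{ij}=H_{k-2}(\ka|ij)$ for $i\ne j$.

We recall some standard facts, see \cite{Ga,HS,LT}. The cone $\Gamma_k$ is convex and $F^{1/k}$ is concave in it. If $\ka\in\Gamma_k$, then $(\ka|i)\in\Gamma_{k-1}$. If $(h_{ij})$ and $(b_{ij})$ are admissible, then $F^{ij}b_{ij}>0$, where $F^{ij}=\pa F/\pa h_{ij}$. For $\ka\in\bar\Gamma_k$ with $\ka_1\ge\dots\ge\ka_n$ and $\mu=(-\ka_n)^+$ we have $|\ka|\le H$ and
\begin{gather}
\mu\le n\ka_k,\qquad \ka_1\cdots\ka_{k-1}\le H_{k-1}\le\cF,\qquad
\cF\ge cF^{\frac{k-1}k},\label{a}\\
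F_1\le\dots\le F_n,\qquad \ka_1F_1\ge cF,\qquad\text{hence}\quad Q\ge cHF.\label{b}
\end{gather}
The following identities are immediate from the definitions:
\begin{gather}
F_i\sum_p\xi_p=\sum_pF_p\xi_p+\sum_pF_{ip}(\ka_p-\ka_i)\xi_p,\qquad
F_{ip}(\ka_p-\ka_i)=F_i-F_p,\label{i1}\\
\sum_pF_{ip}\ka_p^2=(H+(k-1)\ka_i)F_i-kF,\qquad
\sum_pF_{ip}\ka_p=(k-1)F_i,\label{i2}\\
\ka_i\sum_pF_{ip}=\cF-(n-k+1)F_i.\label{i3}
\end{gather}
In $\bar\Gamma_k$ they imply
\begin{equation}\label{i4}
|\ka_i|\sum_pF_{ip}\le n\cF,\qquad
\sum_pF_{ip}(\ka_p-\ka_i)^2\le F_i(H+k|\ka_i|)+n|\ka_i|\cF .
\end{equation}

\begin{lem}
Let $\ka\in\bar\Gamma_k$ be ordered as above. Then
\begin{gather}
F\ge\ka_1\cdots\ka_{k-1}(\ka_k-C\mu),\label{c}\\
F_i\ge\frac\cF n\quad\text{if }\ka_i\le0,\qquad
F_i\ge\frac{c\mu^2}{(\ka_i+\mu)^2}\,\cF\quad\text{if }\ka_i>0.\label{d}
\end{gather}
\end{lem}

\begin{proof}
A negative monomial of $F$ has a factor in $[-\mu,0)$. By \eqref{a}, the product of its other factors is at most $C\ka_1\cdots\ka_{k-1}$ in absolute value. This proves \eqref{c}. The first part of \eqref{d} follows from \eqref{i3}. For the second part assume $\mu>0$ and put $s=H_{k-1}(\ka|in)$. Then $(\ka_i+\mu)s=\ka_iF_i+\mu F_n\ge\mu F_n$, and Newton's inequality gives
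\[
F_iF_n=FF_{in}+s^2-H_k(\ka|in)H_{k-2}(\ka|in)\ge s^2/k.\qedhere
\]
\end{proof}

\begin{lem}\label{concave}
There are $\delta,\e_0>0$ with the following property. If $\ka\in\Gamma_k$ and its $k$-th largest component is at most $\delta H$, then, for every $i$ and every $\xi\in\R^n$,
\begin{equation}\label{conc}
(1+\e_0)\frac{F_i}H\Big(\sum_p\xi_p\Big)^2\le
-\sum_{p,q}F_{pq}\xi_p\xi_q+2\sum_pF_{ip}\xi_p^2+\frac CF\Big(\sum_pF_p\xi_p\Big)^2 .
\end{equation}
\end{lem}

\begin{proof}
Write $x=\ka_i$ and $\ka'=(\ka|i)$. We regard
\[
\sigma=H_1(\ka'),\quad b=H_{k-1}(\ka'),\quad a=H_k(\ka'),\quad
e=H_{k+1}(\ka'),\quad y=-a/b
\]
as functions of $\ka'\in\Gamma_{k-1}$. A subscript $p\ne i$ on them denotes a partial derivative, and a dot denotes the derivative in the direction $\xi$. Then $\sigma>0$, $b=F_i$, $b_p=F_{ip}>0$ and $F=b(x-y)$. The function $y$ is convex, since its open epigraph is $\Gamma_k$. Put
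\[
S=\sum_p\xi_p,\qquad \hat S=\dot y+\dot\sigma,\qquad
U=\sum_{p\ne i}b_p\xi_p^2,\qquad \beta=\dot b/b .
\]
Let $\lam\in\pa\Gamma_k$ arise from $\ka$ by replacing $x$ with $y$. Quantities evaluated at $\lam$ carry a hat. Thus $\hat F=0$, $\hat F_i=b$, $\hat H=y+\sigma\ge|y|$ and $H=\hat H+(x-y)$. Let $\mu=-\min_p\lam_p\ge0$. By \eqref{a}, $\mu\le n\delta H$. We claim that
\begin{equation}\label{claim}
b\hat S^2\le(\tfrac78\hat H+C\mu)(b\ddot y+2U).
\end{equation}

Let us first deduce the lemma from this. Differentiating $F=b(x-y)$ and using the concavity of $b^{1/(k-1)}$, we find $S-\dot F/b=\hat S-(x-y)\beta$ and
\[
-\ddot F=b\ddot y+F(2\beta^2-\ddot b/b)-2\beta\dot F
\ge b\ddot y+\tfrac k{k-1}F\beta^2-2\beta\dot F
\ge b\ddot y+\tfrac{k+1}kF\beta^2-C\dot F^2/F .
\]
Hence, by \eqref{claim} and the Cauchy--Schwarz inequality,
\[
b(S-\dot F/b)^2\le\big(\tfrac78\hat H+C\mu+\tfrac k{k+1}(x-y)\big)
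\big(-\ddot F+2U+C\dot F^2/F\big).
\]
For small $\delta$ the first factor is at most $(1-c)H$. Since $bH\ge cF$ by \eqref{b}, inequality \eqref{conc} follows.

To prove \eqref{claim}, let $\hat\xi$ be $\xi$ with $\xi_i$ replaced by $\dot y$. It is tangent to $\{F=0\}$ at $\lam$, so \eqref{i1} gives
\begin{equation}\label{hatS}
b\hat S=\sum_{p\ne i}b_p\lam_p\xi_p-y\dot b .
\end{equation}
Let $K$ be a large constant, to be fixed in Case 2. Note that $\mu=0$ forces $y=0$.

\smallskip
\emph{Case} 1: $y\le K\mu$. Then $|y|\le K\mu$, and \eqref{d} shows that $|y|\hat\cF\le C(K)\mu b$. From \eqref{hatS} and \eqref{i4} we get $b\hat S^2\le(\hat H+C(K)\mu)U$, which implies \eqref{claim}.

\smallskip
\emph{Case} 2: $y>K\mu$. Now $\mu>0$, and the constants below do not depend on $K$. By \eqref{a} and \eqref{c}, the $k-1$ largest components of $\lam$ are at least $\mu/n$, and all others are $O(\mu)$. For large $K$, the number $y$ is among the former. Let $P$ be their product. By \eqref{a} and \eqref{d}, $b\ge cP\mu^2/y^2$. Estimating each monomial of $e$ and $e_p$, we obtain
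\begin{equation}\label{ee}
|e|\le\frac{CP\mu^3}y\le Cby\mu,\qquad
|e_p|\le\frac{CP\mu^3}{y(\lam_p^++\mu)}\le\frac{Cby\mu}{\lam_p^++\mu}.
\end{equation}
We have $b=\lam_pb_p+a_p$. If $a_p>0$, then $(\lam|ip)\in\Gamma_{k-1}$. The $(k-1)$-st largest component of this vector is $O(\mu)$, so \eqref{a}, applied with $k-1$ in place of $k$, yields $a_p\le C\mu b_p$. In either case
\begin{equation}\label{bp}
b/b_p\le\lam_p+C\mu,\qquad\text{and therefore}\qquad
\sum_{p\ne i}e_p^2/b_p\le Cby^2\mu .
\end{equation}

The bilinear form $B=-(\hat F_{pq})$ is positive semidefinite on the tangent space of $\{F=0\}$ at $\lam$, because $B(\hat\xi,\hat\xi)=b\ddot y$ for every $\xi$. We test it with the tangent vector $v$ given by $v_p=\lam_p^2-\delta_{ip}\hat Q/b$. On $\{F=0\}$ we have $H_{k+1}=e-a^2/b$, $Q=-(k+1)H_{k+1}$ and $\pa H_{k+1}/\pa\ka_p=-F_p\ka_p$. Consequently
\[
\hat Q=(k+1)(by^2-e)=(k+1)by^2\,(1+O(K^{-1})),
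\]
and \eqref{i2} gives
\begin{align*}
B(v,v)&=\hat Q(\hat H+2(k-1)y)-(k-1)\sum_p\hat F_p\lam_p^3
\le\hat Q\big(\sigma+(2k-1)y+k\mu\big),\\
B(v,\hat\xi)&=\frac{\hat Q}b\dot b-(k-1)\sum_p\hat F_p\lam_p\hat\xi_p
=\frac{2ky^2}{\vt}\,\dot b+(k-1)(2y\dot a+\dot e),
\end{align*}
where $2ky^2/\vt=\hat Q/b+(k-1)y^2$, so that $\vt=1+O(K^{-1})$. We solve the last equation for $y\dot b$, insert the result in \eqref{hatS}, and use $a_p=b-\lam_pb_p$. With $t=\frac{k-1}k\vt$ we arrive at
\[
b\hat S=-\frac{\vt}{2ky}B(v,\hat\xi)+\sum_{p\ne i}\om_p\xi_p,\qquad
\om_p=(1-t)b_p\lam_p+tb+\frac t{2y}e_p .
\]
By \eqref{i2}, $\sum b_p\lam_p^2=b(\sigma+ky)$. Together with \eqref{bp} this gives
\[
\sum_{p\ne i}\frac{((1-t)b_p\lam_p+tb)^2}{b_p}\le b\big(\sigma+k(1-t)^2y+C\mu\big),
\]
and hence $\sum\om_p^2/b_p\le b(\sigma+y/k+CK^{-1/2}\hat H)$. The Cauchy--Schwarz inequality now yields
\[
b\hat S^2\le\Big\{\Big(\frac12+\frac{k+1}{4k^2}\Big)\sigma
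+\Big(\frac12+\frac{3k-1}{4k^2}\Big)y+\frac{C\hat H}{\sqrt K}\Big\}(b\ddot y+2U).
\]
For $k\ge2$ the coefficients of $\sigma$ and $y$ are at most $13/16$. Thus \eqref{claim} holds when $K$ is large.
\end{proof}

\section{The linearized problem}\label{S3}

Let $M\subset\bar\Omega$ be an admissible graph of class $C^4$ solving \eqref{eq}. We write $|\xi|_F^2=F^{ij}\xi_i\xi_j$. Pointwise computations use an orthonormal frame in which $A$ is diagonal and $\ka_1\ge\dots\ge\ka_n$. For a vector field $Y$ in $N$ put $\theta_Y=\spd Y\nu$.

\begin{lem}
For every function $\chi$ and every vector field $Y$ in $N$,
\begin{align}
F^{ij}\chi_{ij}&=F^{ij}\chi_{\alpha\beta}x_i^\alpha x_j^\beta+kF\chi_\alpha\nu^\alpha,\label{chi0}\\
(\theta_Y)_i&=h_i^p\spd Y{x_p}+\spd{\bar\nabla_{x_i}Y}\nu,\label{th1}\\
F^{ij}(\theta_Y)_{ij}&=Q\theta_Y+Y^\top(F)+2F^{ij}h_i^p\spd{\bar\nabla_{x_j}Y}{x_p}
+kF\spd{\bar\nabla_\nu Y}\nu\label{th2}\\
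&\quad+F^{ij}\spd{\bar\nabla^2Y(x_i,x_j)}\nu+F^{ij}\bar R(\nu,x_i,Y^\top,x_j).\notag
\end{align}
Moreover,
\begin{equation}\label{simons}
F^{pq}h_{ij;pq}=\nabla_i\nabla_jF-F^{pq,rs}h_{pq;i}h_{rs;j}+Qh_{ij}-kFh_i^ph_{pj}+\mathcal R_{ij},
\end{equation}
where $\mathcal R_{ij}$ is a sum of contractions of $F^{pq}$ with $\bar R\otimes A$ and $\bar\nabla\bar R$.
\end{lem}

\begin{proof}
The first three formulas follow by differentiation from \eqref{gwc}. The last one is the usual consequence of the Ricci identities and the equations of Gau{\ss} and Codazzi, cf.\ \cite[Lemma 3.3]{E} and \cite[Section 2.4]{G3}.
\end{proof}

Fix $c_0>1$, and let $E$ be the compact set of past directed unit vectors over $\bar\Omega$ with $\tv\le c_0$. Let $\cM$ be the class of all admissible $C^4$-graphs in $\bar\Omega$ whose normals lie in $E$ and which solve \eqref{eq} for some $f$ such that, along $M$, $f\ge c_0^{-1}$ and the derivatives of $f$ of order $0,1,2$ are bounded by $c_0$. For $M\in\cM$ define
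\begin{equation}
\cL\varphi=F^{ij}\varphi_{ij}-f_{\nu^\beta}x^\beta_pg^{pq}\varphi_q .
\end{equation}
The first order part cancels the highest derivatives that arise when $f(x,\nu)$ is differentiated. Note that $H\ge c$, $\cF\ge c$, $Q\ge cH$ and $\sum F_i|\ka_i|\le\sqrt{Q\cF}$. We therefore obtain the following formulas.

\begin{lem}
Uniformly for $M\in\cM$,
\begin{align}
\cL\chi&=F^{ij}\chi_{\alpha\beta}x_i^\alpha x_j^\beta+O(\nnorm{d\chi}),\label{Lchi}\\
\nabla\theta_Y&=AY^\top+O(1),\qquad
\cL\theta_Y=Q\theta_Y+O(\cF+\sqrt{Q\cF}),\label{Lth}\\
\cL h_{ij}&=-F^{pq,rs}h_{pq;i}h_{rs;j}+Qh_{ij}+O(H^2+\cF H),\label{Lh}
\end{align}
where the constants in \eqref{Lth} depend on the $C^2$-norm of $Y$. In particular,
\begin{gather}
\cL\Theta\ge cQ-C\cF,\label{LTheta}\\
\cL\log H\ge\frac\cE H-|\nabla\log H|_F^2-C(H+\cF),\label{LH}
\end{gather}
where
\begin{equation}\label{E}
\cE=\sum_i\sum_{p,q}F_{pq}\big(h_{pq;i}^2-h_{pp;i}h_{qq;i}\big).
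\end{equation}
\end{lem}

Any $\phi\in C^2(E)$ is locally a function of $x$ and the $\theta_{\pa_\alpha}$. Hence $\phi=\phi(x,\nu)$ satisfies
\begin{equation}\label{Lphi}
|\nabla_i\phi|\le C_\phi(1+|\ka_i|),\qquad |\cL\phi|\le C_\phi(Q+\cF).
\end{equation}
Finally, the concavity of $F^{1/k}$ gives
\begin{equation}\label{diag}
-\sum_{p,q}F_{pq}h_{pp;i}h_{qq;i}\ge-|\nabla_iF|^2/F\ge-CH^2 .
\end{equation}

\section{Lower order estimates}

The $C^1$-estimate is an adaptation of Gerhardt's argument, cf.\ \cite{G2} and \cite[Section 4]{E}. It is the only place where the growth of $f$ matters.

\begin{prop}\label{C1}
Let $f$ satisfy \eqref{growth}. Every admissible solution $M=\graph u\subset\bar\Omega$ of class $C^4$ satisfies $\tv\le C$, where $C$ depends only on $\Omega$, $k$, $c_2$ and $c_3$.
\end{prop}

\begin{proof}
Let $T=e^{-\psi}\pa_0$ and $V=T^\top=-e^\psi\nabla u$. Then $\tv=\theta_T$ and $|V|^2=\tv^2-1$. An orthonormal frame $(\nu,e_1,\dots,e_n)$ is the image of an orthonormal frame of the reference metric under a boost with Lorentz factor $\tv$. So its vectors, and also the exterior products of any two of them, have reference norm at most $2\tv$. With $s=\tv\sqrt\cF$, formulas \eqref{chi0}--\eqref{th2} and \eqref{growth} give
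\begin{gather*}
\nabla\tv=AV+O(\tv^2),\qquad F^{ij}u_{ij}\le Cs^2,\\
F^{ij}\tv_{ij}\ge\tv\,(Q-Cs\sqrt Q-Cs^2)-C\tv^{k+2}-C\tv^k|AV| .
\end{gather*}
In the second estimate we used $\nu^0<0$.

Let $w=\log\tv+\varphi$, where $\varphi=e^{\lam(\max u_2-u)}$ and $\lam$ is large, and put $\Lambda=\lam\varphi\ge\lam$. Suppose $\tv\ge2$ at a maximum point of $w$. There $\nabla\tv=\Lambda\tv\nabla u$, so
\[
(\ka_i+\Lambda e^{-\psi}\tv)V_i=O(\tv^2),\qquad |AV|\le C\Lambda\tv^2 .
\]
For large $\lam$ it follows that $\ka_i\le-\tv$ for an index $i$ with $|V_i|\ge|V|/\sqrt n$. By \eqref{d} and \eqref{a},
\[
|\nabla u|_F^2\ge cs^2,\qquad s^2\ge c\tv^{k+1}.
\]
The quantity $X=|\nabla\log\tv|_F$ satisfies both $X\le\sqrt Q+Cs$ and $X\le C\Lambda s$. Completing the square, we infer $Q-Cs\sqrt Q\ge X^2-C\Lambda s^2$. Therefore
\[
0\ge F^{ij}w_{ij}\ge\lam\Lambda|\nabla u|_F^2-C\Lambda s^2\ge(c\lam-C)\Lambda s^2,
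\]
which is false for large $\lam$. So $\tv\le2$ at the maximum of $w$.
\end{proof}

From now on constants depend only on $\Omega$, $k$ and $c_0$, unless stated otherwise. Fix $\om_0>0$ such that $|Du|\le\om_0/4$ for all graphs in $\cM$.

The next lemma is a one-sided Harnack inequality for the derivatives of $u$. It uses that $F$ is uniformly elliptic in the directions of negative curvature, an observation that also underlies the gradient estimates in \cite{Ko,CW}.

\begin{lem}\label{harnack}
For each $\gamma\in(0,1)$ there is $\tau\in(0,1)$ with the following property. Let $\graph u\in\cM$, $|e|=1$, $0<\om\le\om_0$ and $r\le\tau\om$. Suppose that in $B_{2r}(x_0)$ any two values of $Du$ differ by at most $\om$ and $D_eu\ge m$. If
\[
u(x_0+re)-u(x_0)\ge(m+\gamma\om)r,
\]
then $D_eu(x_0)\ge m+\tau\om$.
\end{lem}

\begin{proof}
We may assume $D_eu(x_0)\le m+\om$. Let $m'=m-\tau_2\om$, where $\tau_2\in(0,1)$ will be chosen below. Introduce coordinates $(t,y,z)$ in $N$, with $y\perp e$, by
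\[
x=x_0+r(te+y),\qquad x^0=u(x_0)+r\big(m't+Du(x_0)\cdot y+\om z\big),
\]
and put
\[
g=1+t-4\gamma^{-2}(|y|^2+z^2).
\]
We work on the part of $M$ where $|t|\le1$ and $|y|\le1$. There $z$ is a function of $(t,y)$ with $z(0,0)=0$, $z(1,0)\ge\gamma$, $|D_yz|\le1$ and $|D_tz|\le3$. Hence $g\le2$, $g(x_0)=1$, and $g\le0$ on the boundary of this part. Since $r\le\om$, \eqref{Lchi} and the chain rule give
\begin{equation}\label{gest}
\nnorm{dg}\le\frac{C_\gamma}{\om r},\qquad |\cL g|\le\frac{C_\gamma\cF}{r^2}.
\end{equation}
The vector field $Y=e^i\pa_i+m'\pa_0$ satisfies $Y(g)=1/r$, and by \eqref{normal}
\[
\vt:=-\theta_Y=\Theta\,(D_eu-m'),\qquad c\tau_2\om\le\vt\le C .
\]
By \eqref{Lth}, $\cL\vt/\vt\le2Q+C\cF/\vt^2$. By \eqref{LTheta} we can fix $\beta$ with $\beta\cL\Theta\ge3Q-C\cF$. For a large constant $p$ consider
\[
w=p\log g-\log\vt+\beta\Theta
\]
at a point $x_1$ where it attains its maximum over $\{g>0\}$. There
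\begin{equation}\label{crit}
p\,\frac{\nabla g}g=\frac{\nabla\vt}\vt-\beta\nabla\Theta=-\frac{AZ+O(1)}\vt,
\qquad Z=Y^\top+\beta\vt\,\pa_0^\top .
\end{equation}
As $|\nabla\Theta|_F^2\le C(Q+\cF)$, the first equality shows that
\[
p^2g^{-2}|\nabla g|_F^2\le C\big(\vt^{-2}|\nabla\vt|_F^2+Q+\cF\big).
\]
Hence
\begin{equation}\label{Lw}
0\ge\cL w\ge(cp^2-p)\frac{|\nabla g|_F^2}{g^2}-\frac{C_\gamma p\,\cF}{r^2g}-\frac{C\cF}{\vt^2}.
\end{equation}

Since $Z=Y+O(\vt)$, \eqref{gest} provides $\tau_1=\tau_1(\gamma)>0$ such that $\spd{\nabla g}Z\ge1/(2r)$ whenever $\vt\le\tau_1\om$. Suppose $\vt(x_1)\le\tau_1\om$. Let $\Pi$ be the projection onto the span of the eigenvectors of $A$ with negative eigenvalues. Then $-\spd{AZ}Z\le-\spd{\Pi AZ}Z$, and \eqref{crit} implies
\[
\frac1{2r}\le C|\Pi\nabla g|+\frac C\vt .
\]
If $r/\vt$ is small, we conclude from \eqref{d} that $|\nabla g|_F^2\ge c\cF/r^2$. This contradicts \eqref{Lw} when $p=p(\gamma)$ is large.

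Thus $\vt(x_1)>\tau_1\om$, provided $r/\vt$ is small. Now $w(x_0)\le w(x_1)$ gives $D_eu(x_0)-m'\ge c2^{-p}\tau_1\om$. None of $c,p,\tau_1$ depends on $\tau_2$, so we can choose $\tau_2$ with $2\tau_2\le c2^{-p}\tau_1$. Finally we take $\tau\le\tau_2$ so small that $r/\vt\le C\tau/\tau_2$ is as small as required.
\end{proof}

\begin{cor}\label{flat}
There is $\e_1>0$ such that the following holds for $\graph u\in\cM$ and affine $\ell$. If $|D(u-\ell)|\le\om\le\om_0/2$ in a ball $B_r$, and
\[
r\le\e_1\om,\qquad r^{-n}\int_{B_r}|u-\ell|\le\e_1\om r,
\]
then $|D(u-\ell)|\le\om/2$ in $B_{r/2}$.
\end{cor}

\begin{proof}
Let $\tau=\tau(1/8)$ and $s=\tau r/8$. For small $\e_1$, the Lipschitz bound and the integral bound give $|u-\ell|\le\om s/8$ in $B_r$. Fix a unit vector $e$, and let $m_i\ge-\om$ be the infimum of $D_e(u-\ell)$ over $B_{r-2is}$. As long as $m_i\le-\om/2$, Lemma~\ref{harnack}, with $s$ and $2\om$ in place of $r$ and $\om$, yields $m_{i+1}\ge m_i+2\tau\om$. So $m_i>-\om/2$ for some $i\le1+1/(4\tau)$, and for this $i$ we have $r-2is\ge r/2$.
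\end{proof}

We can now prove the Liouville theorem.

\begin{prop}\label{liouville}
Let $\graph u_j\in\cM$, let $x_j$ converge in a chart, and let $r_j\to0$. Suppose that
\[
w_j(y)=r_j^{-1}\{u_j(x_j+r_jy)-u_j(x_j)\}
\]
converges to $w$ in $C^1_{\mathrm{loc}}(\R^n)$. Then $Dw(\R^n)$ lies in an affine subspace of dimension at most $k-1$.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the closed convex hull of the bounded set $Dw(\R^n)$, and put $m(y)=\min_{q\in\mathcal K}q\cdot y$. Clearly $w\ge m$. Given a unit vector $e$ and $\gamma\in(0,1)$, choose $y_0$ with $D_ew(y_0)<m(e)+\tau\om_0/2$, where $\tau=\tau(\gamma)$. We claim that
\[
w(y_0+Re)-w(y_0)\le(m(e)+\gamma\om_0)R\qquad\forall\,R>0 .
\]
Otherwise Lemma~\ref{harnack} applies to $u_j$, for large $j$, with $r=Rr_j$, $\om=\om_0$ and $m=m(e)-\tau\om_0/2$. In the limit it gives $D_ew(y_0)\ge m(e)+\tau\om_0/2$, a contradiction. Since $w$ is Lipschitz and $\gamma$ is arbitrary, $w(Ry)/R\to m(y)$ locally uniformly as $R\to\infty$. After passing to a diagonal subsequence, we find $s_j\to0$ such that
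\[
\tilde w_j(y)=s_j^{-1}\{u_j(x_j+s_jy)-u_j(x_j)\}\to m(y)
\]
locally uniformly.

Suppose $\dim\mathcal K\ge k$. Then $m(y)\le q\cdot y-\varrho|y'|$ for some $q$ and $\varrho>0$, where $y=y'+y''$ is an orthogonal splitting with $y'$ in a $k$-dimensional subspace. For any $\Lambda>0$, the function $m-\varphi$, where
\[
\varphi=q\cdot y-\Lambda|y'|^2+|y''|^2,
\]
has a strict local maximum at $0$. So $D^2\tilde w_j\le D^2\varphi$ at suitable points $y_j\to0$. By \eqref{hij} and the min-max principle, $\ka_k\ge c\Lambda/s_j$ and $\ka_n\ge-C/s_j$ at the corresponding points of $\graph u_j$, for large $j$. If $\Lambda$ is large, \eqref{c} gives $F\to\infty$, which contradicts $F\le c_0$.
\end{proof}

\section{Curvature estimates}

Let $\phi\in C^2(E)$ and $\varrho>0$. We call $x_*\in M$ a \emph{$(\phi,\varrho)$-maximum} if
\[
w=\log H+\phi(x,\nu)
\]
attains its maximum over $B_\varrho(x_*)$ at $x_*$. Let $\delta$ be the constant of Lemma~\ref{concave}.

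\begin{lem}\label{degenerate}
There is $H_{\phi,\varrho}$ such that $\ka_k\le\delta H$ at every $(\phi,\varrho)$-maximum of every $M\in\cM$ at which $H\ge H_{\phi,\varrho}$.
\end{lem}

\begin{proof}
In this proof constants may depend on $\phi$. Suppose there are $M_j=\graph u_j\in\cM$ and $(\phi,\varrho)$-maxima $x_j$ with $H_*:=H(x_j)\to\infty$ and $\ka_k(x_j)>\delta H_*$. We have $H\le CH_*$, and hence $|D^2u_j|\le CH_*$, in $B_\varrho(x_j)$. So Proposition~\ref{liouville} applies to a subsequence, with $r_j=1/H_*$. It provides orthonormal vectors $e_a\in\R^n$ and constants $m_a$, $1\le a\le n-k+1$, such that $D_{e_a}u_j\to m_a$ uniformly in $B=B_{r_j}(x_j)$. Put
\[
Y_a=e_a^i\pa_i+m_a\pa_0,\qquad \Xi=\sum_a\theta_{Y_a}^2 .
\]
By \eqref{normal} and \eqref{Lth}, $\Xi=o(1)$ and $|\nabla\Xi|=o(H_*)$ in $B$.

Let $G$ be the set of points of $B$ where $\ka_k\ge\delta H_*/2$ and $|A|\le2H_*$. In $G$, the bound on $F$ and \eqref{c} give $\ka_n\le-cH_*$. By \eqref{d}, and by \eqref{b} applied to $H_{k-1}$ at $(\ka|q)$,
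\begin{equation}\label{unif}
cH_*^{k-1}\le F_p\le CH_*^{k-1},\qquad F_{pq}\ge cH_*^{k-2}\quad(p\ne q).
\end{equation}
Put $X=|\nabla A|/H_*^2$. By the Codazzi equation, every component of $\nabla A$ other than the $h_{ii;i}$ equals, up to $O(1)$, some $h_{pq;i}$ with $p\ne q$. The $h_{ii;i}$ are controlled by the others through $\sum_pF_ph_{pp;i}=O(H)$ and \eqref{unif}. Hence \eqref{E} and \eqref{diag} give $\cE\ge cH_*^{k-2}|\nabla A|^2-CH_*^k$. With \eqref{LH} and \eqref{Lphi} we obtain
\begin{equation}\label{n1}
\cL w\ge H_*^{k+1}(cX^2-C)-CH_*^{k-1}|\nabla w|^2\qquad\text{in }G.
\end{equation}
The vectors $Y_a^\top=Y_a+o(1)$ are uniformly linearly independent. Their span meets the span of the first $k$ principal directions nontrivially, so $\sum_a|AY_a^\top|^2\ge c\ka_k^2$. By \eqref{Lth} and \eqref{unif}, for large $j$,
\begin{equation}\label{n2}
\cL\Xi\ge cH_*^{k+1}\qquad\text{in }G .
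\end{equation}

Choose a smooth $O(n)$-invariant function $0\le\zeta_0\le1$ on the symmetric matrices which equals $1$ on $\{\ka_k\ge\delta,\ |A|\le1\}$ and is supported in $\{\ka_k>\delta/2,\ |A|<2\}$. Choose $0\le\eta\le1$ in $C_c^\infty(B_1(0))$ with $\eta(0)=1$. The function
\[
\zeta=\zeta_0(A/H_*)\,\eta(H_*(x-x_j))
\]
is supported in $G$ and equals $1$ at $x_j$. By \eqref{Lh},
\begin{equation}\label{n3}
|\nabla\zeta|\le CH_*(1+X),\qquad |\cL\zeta|\le CH_*^{k+1}(1+X^2).
\end{equation}
For constants $0<\e<1<K$ consider
\[
\hat w=w+\e\,\zeta\,(1+K\Xi).
\]
Take $j$ so large that $K\Xi\le1$ and $K|\nabla\Xi|\le H_*$ in $B$. We have $\hat w(x_j)\ge\max_{\bar B}w+\e$. So $\zeta\ge1/2$ at a maximum point of $\hat w$ in $\bar B$, and this point is an interior point of $G$. There $|\nabla w|\le C\e H_*(1+X)$, and \eqref{n1}--\eqref{n3} give
\[
0\ge H_*^{-k-1}\cL\hat w\ge(c-C\e)X^2-C+c\,\e K,
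\]
with constants independent of $\e$ and $K$. Choosing first $\e$ small and then $K$ large, we reach a contradiction.
\end{proof}

\begin{prop}\label{maxpoint}
There are constants $\e_2,C_1>0$, independent of $\phi$ and $\varrho$, such that
\begin{equation}\label{mp}
\cL\phi+\e_2|\nabla\phi|_F^2\le C_1(H+\cF)
\end{equation}
at every $(\phi,\varrho)$-maximum of every $M\in\cM$ at which $H$ exceeds a constant depending on $\phi$ and $\varrho$.
\end{prop}

\begin{proof}
By Lemma~\ref{degenerate} we may assume $\ka_k\le\delta H$. Fix $i$ and put
\[
\xi_p=h_{pp;i},\qquad \tilde\xi_p=h_{pi;p}=\xi_p+O(1),\qquad
S=\sum_p\xi_p=\nabla_iH,\qquad \tilde U=\sum_pF_{ip}\tilde\xi_p^2 .
\]
By \eqref{E}, $\cE\ge\sum_i\cE_i$, where $\cE_i=-\sum F_{pq}\xi_p\xi_q+2\tilde U$. We claim that, for some $\e_2\in(0,\frac12)$,
\begin{equation}\label{Ei}
\cE_i\ge(1+\e_2)F_iS^2/H-CH^2-C_\phi\cF .
\end{equation}

If $|\ka_i|\ge1$, then $\sum_pF_{ip}\le n\cF$ by \eqref{i4}. Hence, for any $\e\in(0,1)$, we have $\tilde U\ge(1-\e)\sum F_{ip}\xi_p^2-C_\e\cF$. Now \eqref{Ei} follows from \eqref{diag} and from Lemma~\ref{concave} multiplied by $1-\e$, with $\e=\e(n,k)$ small.

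If $|\ka_i|<1$, then $\nabla_iF=O(1)$. Moreover $|S|\le C_\phi H$, because $\nabla w=0$. From \eqref{i1} we get
\[
F_iS=\sum_pF_{ip}(\ka_p-\ka_i)\tilde\xi_p+O(\cF).
\]
Multiplying by $S$ and using \eqref{i4}, we find
\[
F_iS^2\le H\tilde U+\frac{S^2}{4H}(F_iH+C\cF)+C\cF|S|
\le H\tilde U+\tfrac14F_iS^2+C_\phi\cF H .
\]
Together with \eqref{diag} this proves \eqref{Ei}.

If $H\ge C_\phi$, then \eqref{LH} and \eqref{Ei} yield
\[
\cL\log H\ge\e_2|\nabla\log H|_F^2-C(H+\cF).
\]
It remains to use $\nabla\log H=-\nabla\phi$ and $\cL w\le0$.
\end{proof}

\begin{prop}\label{C2k}
If there is a strictly $k$-convex function $\chi\in C^2(\bar\Omega)$, then the principal curvatures of the hypersurfaces in $\cM$ are uniformly bounded.
\end{prop}

\begin{proof}
As $E$ is compact, the tensor $\chi_{\alpha\beta}x_i^\alpha x_j^\beta-cg_{ij}$ is admissible for some $c>0$. So $\cL\chi\ge c\cF-C$. For $\phi=\lam\Theta+\Lambda\chi$, inequality \eqref{LTheta} and $Q\ge cH$ give
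\[
\cL\phi\ge c\lam H+(c\Lambda-C\lam)\cF-C\Lambda .
\]
Choose first $\lam$ and then $\Lambda$ so large that $\cL\phi\ge(C_1+1)(H+\cF)-C\Lambda$. By Proposition~\ref{maxpoint}, $H$ is bounded at the maximum of $\log H+\phi$, and hence everywhere. Finally, $|A|\le H$.
\end{proof}

\begin{prop}\label{C22}
If $k=2$, then the principal curvatures of the hypersurfaces in $\cM$ are uniformly bounded.
\end{prop}

\begin{proof}
For $k=2$ we have $F_i=H-\ka_i$ and $\ka_2\le H/\sqrt2$. Thus
\begin{equation}\label{k2}
\cF=(n-1)H,\qquad F_i\ge c\cF\quad(i\ge2),\qquad F_1\ka_1^2\ge c\cF .
\end{equation}
Suppose that $M_j=\graph u_j\in\cM$ and $\max_{M_j}H\to\infty$. We may assume that $u_j$ converges uniformly to a Lipschitz function $u$. We shall construct one weight $\phi$ that violates \eqref{mp} in a small ball, and another one that violates it outside a smaller ball.

\smallskip
\emph{Step} 1: \emph{a point of twice differentiability.} Integrating $\Delta u_j=H\nu^0+O(1)$ over $M_j$ gives $\int_{M_j}H\le C$. Since $|D^2u_j|\le CH$, the gradient of $u$ has bounded variation. Therefore $u$ has a second order expansion in the mean at almost every point, see the proof of Aleksandrov's theorem in \cite[Section 6.4]{EG}. Take such a point as the origin of a chart. Then
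\begin{equation}\label{taylor}
r^{-n}\int_{B_r}|u-q|=o(r^2)
\end{equation}
for a polynomial $q$ of degree at most two. Its affine part $\ell$ satisfies $|D\ell|\le\om_0/4$ and $r^{-n}\int_{B_r}|u-\ell|\le C_qr^2$. Let $r_0$ be small, and put $r_i=2^{-i}r_0$ and $\om^{(i)}=2^{-i-1}\om_0$. The ratio $r_i/\om^{(i)}$ is small and independent of $i$. By induction on $i$, Corollary~\ref{flat} shows that $|D(u_j-\ell)|\le\om^{(i)}$ in $B_{r_i}$ for all $j\ge j(i)$. Hence
\begin{equation}\label{grad}
\limsup_{j\to\infty}\,\sup_{B_r}|Du_j-Dq(0)|=O(r).
\end{equation}
In particular $u-q$ has Lipschitz constant $O(r)$ in $B_r$, and \eqref{taylor} improves to $\sup_{B_r}|u-q|=o(r^2)$.

\smallskip
\emph{Step} 2: \emph{the inner weight.} For $\sigma>0$, the functions $u_j-q+\sigma|x|^2$ have local minima at points tending to $0$. We apply Remark~\ref{compare} at these points and let first $j\to\infty$ and then $\sigma\to0$. It follows that $\graph q$ is admissible at $0$, with $H_2\ge c_0^{-1}$. Fix $\sigma>0$ so small that the graph of $q+\sigma|x|^2$ is still admissible at $0$, and put
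\[
\chi=x^0-q(x)-\sigma|x|^2 .
\]
At the point $(u(0),0)$, the restriction of the Hessian of $\chi$ to the tangent space of $\{\chi=0\}$ is a positive multiple of the second fundamental form of this level set. So it is admissible. By \eqref{grad}, \eqref{Lchi} and continuity, there is a small $r>0$ such that, for large $j$,
\begin{equation}\label{inner}
\cL\chi\ge c\cF-C\qquad\text{on $M_j$ over }B_r .
\end{equation}
Here and below, constants may depend on $u$ but not on $j$. We may also assume $|u-q|\le\sigma r^2/32$ in $B_r$. After adding $5\sigma r^2/32$ to $\chi$, we have on $M_j$, for large $j$ and with $d=\sigma r^2/32$,
\begin{equation}\label{levels}
\chi\ge d\quad\text{over }B_{r/4},\qquad \chi\le-d\quad\text{over }B_r\setminus B_{r/2}.
\end{equation}
We extend $\chi$ from the region over $\bar B_r$ to a smooth function on $\bar\Omega$.

\smallskip
\emph{Step} 3: \emph{the outer weight.} Choose a Morse function $\rho$ on $\so$. Since $\so$ is connected and $n\ge2$, we can move its critical points into $B_{r/4}$ by a diffeomorphism. Choose a vector field $W$ on $\so$ such that $d\rho(W)\ge1+|d\rho(\pa_0^\top)|$ outside $B_{r/4}$, for all normals in $E$. We regard $\rho$ and $W$ as independent of $x^0$, and define
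\[
\Phi=\Theta\,e^{s},\qquad s=\theta_W/\Theta .
\]
As a function of $(\Theta,\theta_W)$, $\Phi$ is convex and homogeneous of degree one. So \eqref{Lth} gives
\[
\cL\Phi\ge cQ-C\cF,\qquad \nabla\Phi=AZ+O(1),\qquad Z=e^s(W-s\,\pa_0+\pa_0^\top),
\]
where we used that $W-s\pa_0$ is tangent to $M_j$. Outside $B_{r/4}$ we have $\spd Z{\nabla\rho}\ge c$.

Put $\phi_1=\rho+\e\Phi$ with a small $\e>0$. Then $\cL\phi_1\ge c\e Q-C\cF$. We claim that at each point outside $B_{r/4}$ where $H$ is large,
\begin{equation}\label{outer}
\cL\phi_1\ge\cF\qquad\text{or}\qquad|\nabla\phi_1|_F^2\ge c_\e\cF .
\end{equation}
If the first inequality fails, then $Q\le C\cF/\e$. By \eqref{k2}, $|\ka_i|\le C\e^{-1/2}$ for $i\ge2$, and hence
\[
\nabla_i\phi_1=\nabla_i\rho+O(\sqrt\e)\qquad(i\ge2).
\]
Since $\spd Z{\nabla\rho}\ge c$, one of the numbers $|\nabla_2\rho|,\dots,|\nabla_n\rho|,|Z_1|$ is at least some $c'>0$ independent of $\e$. If it is $|\nabla_i\rho|$, then $|\nabla_i\phi_1|\ge c'/2$ for small $\e$. If it is $|Z_1|$, then $|\nabla_1\phi_1|\ge c'\e\ka_1/2$ for large $H$. In both cases \eqref{k2} gives the second inequality in \eqref{outer}.

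\smallskip
\emph{Step} 4: \emph{conclusion.} By \eqref{outer} and $\cL\phi_1\ge-C\cF$, we can fix $\lam$ so large that $\lam\phi_1$ violates \eqref{mp} outside $B_{r/4}$ wherever $H$ is large. By \eqref{inner}, we can fix $\Lambda$ so large that $\Lambda\chi$ violates \eqref{mp} over $B_r$ wherever $H$ is large, and that $\Lambda d>\lam\max_E|\phi_1|$. Define on $M_j$
\[
\phi=\max(\lam\phi_1,\Lambda\chi)\quad\text{over }B_r,\qquad
\phi=\lam\phi_1\quad\text{elsewhere}.
\]
By \eqref{levels}, $\phi$ is continuous. Let $x_j$ be a maximum point of $\log H+\phi$. Then $H(x_j)\to\infty$. If $\phi=\lam\phi_1$ at $x_j$, then $x_j\notin B_{r/4}$, and $x_j$ is a global maximum point of $\log H+\lam\phi_1$. Otherwise $x_j\in B_{r/2}$, and $x_j$ is a $(\Lambda\chi,r/2)$-maximum. Both alternatives contradict Proposition~\ref{maxpoint} for large $j$.
\end{proof}

The signature of $N$ has played only a small part in these arguments, which leads to the Euclidean result.

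\begin{proof}[Proof of Theorem~\ref{euclid}]
Use $x^0=\log|X|$, so that $M$ is a graph over $S^n$ in a fixed annulus, with bounded gradient. We have $\pa_0=X$ and $\Theta=\spd X\nu$. The formulas $(\nu_\alpha)=\Theta(1,-u_i)$, \eqref{hij}, \eqref{th1}, \eqref{Lchi}, \eqref{Lphi} and \eqref{diag} remain valid. In \eqref{Lth} and \eqref{Lh}, the terms $Q\theta_Y$ and $Qh_{ij}$ change sign. Hence \eqref{LTheta} holds for $-\Theta$, and the right-hand side of \eqref{LH} acquires the term $-Q$.

In the proof of Lemma~\ref{harnack} we replace $\beta$ by $-\beta$; the upper bound for $\cL\vt/\vt$ still holds. The proof of Proposition~\ref{liouville} is unchanged. In Lemma~\ref{degenerate}, the term $-Q=O(H_*^{k+1})$ is absorbed in \eqref{n1}. So Proposition~\ref{maxpoint} holds with $Q$ added to the right-hand side of \eqref{mp}. The function $\phi=-\lam\Theta+\Lambda|X|^2$ satisfies
\[
\cL\phi\ge c\lam Q+(2\Lambda-C\lam)\cF-C\Lambda .
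\]
Since $Q\ge cH$, we conclude as in Proposition~\ref{C2k}.
\end{proof}

\section{Existence of a solution}

We deform \eqref{eq} into a problem with exactly one solution, an approach that is also taken in \cite{G4}.

\begin{lem}\label{start}
There is a smooth positive function $f_0=f_0(x)$ on $\bar\Omega$ such that $f_0<F$ on $M_2$, $f_0>F$ on $M_1$, and the equation $F=f_0$ has exactly one admissible solution $M_0$ among the $C^2$-graphs in $\bar\Omega$. This solution is smooth, lies in $\Omega$, and the linearization of $F-f_0$ at $M_0$ is invertible.
\end{lem}

\begin{proof}
Since $M_2$ is compact and admissible, there are $s_0>0$ and a smooth $\tilde u$ with $u_1<\tilde u<u_2\le\tilde u+s_0$ such that the graphs of $\tilde u+s$, $|s|\le3s_0$, are spacelike and admissible. Let $\beta$ be a smooth nondecreasing function with $\beta(s)=s$ for $s\ge-2s_0$ which is constant for $s\le-3s_0$. For $\e>0$,
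\[
\vt=\beta(x^0-\tilde u)+\e x^0
\]
has timelike gradient in $\bar\Omega$ and increases towards the future. For small $\e$, the set $M_0=\{\vt=0\}$ is a smooth graph in $\Omega$, and the level sets of $\vt$ are admissible at all points of $\bar\Omega\cap\{\vt\ge-s_0\}$. Let $F_\vt(x)$ be the value of $F$ for the level set through $x$. Choose a smooth $\hat f>0$ on $\bar\Omega$ which equals $F_\vt$ where $\vt\ge-s_0/2$, and put
\[
f_0=\hat f\,e^{-\Lambda\vt}.
\]
For large $\Lambda$ the inequalities on $M_1$ and $M_2$ hold, and $F_\vt-f_0$ has the same sign as $\vt$. Thus $M_0$ is a solution. On any admissible solution, Remark~\ref{compare} excludes both a positive maximum and a negative minimum of $\vt$, which proves uniqueness.

The linearization at $M_0$ has the form $-a^{ij}D_iD_j+b^iD_i+c+\Lambda\hat f\,\pa_0\vt$, where $(a^{ij})>0$ and the coefficients $a^{ij},b^i,c$ do not depend on $\Lambda$. It is invertible when $\Lambda$ is large.
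\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $0\le t\le1$ let $f_t=tf+(1-t)f_0$. These functions satisfy \eqref{growth} uniformly. Consider admissible solutions $\graph u\subset\bar\Omega$ of $F=f_t$ with $u\in C^{4,\alpha}$. By Proposition~\ref{C1} they all belong to one class $\cM$. By Proposition~\ref{C22} in case (i), and by Proposition~\ref{C2k} in case (ii), their principal curvatures stay in a compact subset of $\Gamma_k$. The equation $F^{1/k}=f_t^{1/k}$ is concave in $D^2u$. So the Evans--Krylov and Schauder estimates \cite[Chapters 6 and 17]{GT} give
\begin{equation}\label{apriori}
|u|_{6,\alpha}\le C
\end{equation}
uniformly in $t$. For $t<1$ the barrier inequalities are strict, and Remark~\ref{compare} shows that $u_1<u<u_2$.

Let $\mathcal O\subset C^{4,\alpha}(\so)$ be the set of all $u$ with spacelike admissible graph such that
\[
u_1<u<u_2,\qquad \tv<R,\qquad F>R^{-1},\qquad |u|_{4,\alpha}<R .
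\]
It is open and bounded, and $F-f_t$ is uniformly elliptic on $\bar{\mathcal O}$. If $R$ is large, $F-f_t$ has no zero on $\pa\mathcal O$ for $t<1$. In this situation Li \cite{Li} defines an integer $\deg(F-f_t,\mathcal O,0)$. It is invariant under homotopies without zeros on $\pa\mathcal O$, it vanishes if there is no zero in $\mathcal O$, and it equals $\pm1$ if there is a single zero and the linearization there is invertible. By Lemma~\ref{start} the degree is $\pm1$ for $t=0$. Hence there is a solution for every $t<1$. By \eqref{apriori}, a sequence of these solutions with $t\to1$ converges in $C^6$ to an admissible solution of \eqref{eq} of class $C^{6,\alpha}$ in $\bar\Omega$.
\end{proof}

\section{A counterexample}

The construction is modelled on the singular solutions of Pogorelov \cite{P} and Urbas \cite{U}. We find a family of upper barriers that pushes every solution down to a place where it cannot be admissible.

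\begin{proof}[Proof of Theorem~\ref{counter}]
Let $\so=S^{k-1}\times T^{n-k+1}$, with the round metric $\sigma$ on the sphere and a flat metric $g_T$ on the torus. Fix $y_0\in S^{k-1}$ and put $\rho=1-\cos\operatorname{dist}(\cdot,y_0)$. With $D$ now denoting the connection of the sphere,
\[
D^2\rho=(1-\rho)\sigma,\qquad |D\rho|^2=\rho(2-\rho).
\]
On $N=\R\times\so$ we take the globally hyperbolic metric
\[
d\bar s^2=-dt^2+e^{-2t}\sigma+e^{-2\Phi}g_T,\qquad \Phi=\tfrac12t^2+(t-4)\rho .
\]
If $u$ is a function on the sphere with spacelike graph, then the second fundamental form has no mixed terms. On the sphere factor it equals
\begin{equation}\label{hs}
h_{ij}=\tv\,(-D_iD_ju+e^{-2u}\sigma_{ij}-2u_iu_j),
\end{equation}
and all directions of the torus are principal, with curvature
\begin{equation}\label{ht}
\mu=\tv\,\{u+\rho+(u-4)e^{2u}\spd{Du}{D\rho}\}.
\end{equation}

For $0<s\le1$ and a small $\e>0$ define
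\[
u^s=\e\,\{2s^{2/3}-(\rho+s)^{2/3}\}.
\]
Then $|u^s|+|Du^s|\le C\e$ uniformly in $s$, so the graphs are uniformly spacelike. We have
\[
-D^2u^s=\tfrac23\e(\rho+s)^{-1/3}\Big\{(1-\rho)\sigma-\frac{d\rho\otimes d\rho}{3(\rho+s)}\Big\}
\ge\tfrac23\e(\rho+s)^{-1/3}(\tfrac13-\rho)\sigma .
\]
Treating $\rho\le1/6$ and $\rho\ge1/6$ separately, we see from \eqref{hs} that $k-1$ principal curvatures are at least $c\e(\rho+s)^{-1/3}$. Where $\rho\le1$, \eqref{ht} gives
\[
\mu/\tv\ge\e\{2s^{2/3}-(\rho+s)^{2/3}+2\rho(\rho+s)^{-1/3}\}\ge\e(\rho+s)^{2/3}.
\]
Where $\rho\ge1$, we have $\mu/\tv\ge1-C\e\ge\e(\rho+s)^{2/3}$. Thus the graphs are strictly convex. Since $k\ge3$ and $\rho+s\le3$, they satisfy
\begin{equation}\label{cstar}
H_k\ge c\,\e^k(\rho+s)^{(3-k)/3}\ge c_*>0,
\end{equation}
with $c_*$ independent of $s$.

Let $f=c_*/2$, $M_2=\graph u^1$ and $M_1=\{t=-3\}$. Then $M_2$ is an upper barrier. By \eqref{ht}, $M_1$ has $n-k+1$ negative principal curvatures at every point. So it is nowhere admissible and is a lower barrier.

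Suppose that $M=\graph u\subset\bar\Omega$ is an admissible $C^2$-solution. By Remark~\ref{compare} and \eqref{cstar}, $u\le u^s$ implies $u<u^s$. The set of $s\in(0,1]$ with $u\le u^s$ is therefore open and closed, and it contains $1$. Letting $s\to0$, we find $u\le0$ on $P=\{y_0\}\times T^{n-k+1}$. At a minimum point of $u_{|_P}$ the directions $\pa_a$ of the torus are tangent to $M$. Since $\rho$ and $D\rho$ vanish on $P$, we have there
\[
h_{ab}=\tv\,\{-\pa_a\pa_bu+u\,e^{-2\Phi}(g_T)_{ab}\}\le0 .
\]
The second fundamental form is thus nonpositive on a subspace of dimension $n-k+1$. Hence $\ka_k\le0$, which is impossible in $\Gamma_k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CT} N.~Chaudhuri and N.~S.~Trudinger, \emph{An Alexsandrov type theorem for $k$-convex functions}, Bull. Austral. Math. Soc. \textbf{71} (2005), 305--314.

\bibitem{CW} K.-S.~Chou and X.-J.~Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. \textbf{54} (2001), 1029--1064.

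\bibitem{DK} S.~Dinew and S.~Ko{\l}odziej, \emph{Liouville and Calabi--Yau type theorems for complex Hessian equations}, Amer. J. Math. \textbf{139} (2017), 403--415.

\bibitem{E} C.~Enz, \emph{The scalar curvature flow in Lorentzian manifolds}, arXiv:0708.2549.

\bibitem{EG} L.~C.~Evans and R.~F.~Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{Ga} L.~G{\aa}rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. \textbf{8} (1959), 957--965.

\bibitem{G1} C.~Gerhardt, \emph{Hypersurfaces of prescribed curvature in Lorentzian manifolds}, Indiana Univ. Math. J. \textbf{49} (2000), 1125--1153.

\bibitem{G2} C.~Gerhardt, \emph{Hypersurfaces of prescribed scalar curvature in Lorentzian manifolds}, J. Reine Angew. Math. \textbf{554} (2003), 157--199.

\bibitem{G3} C.~Gerhardt, \emph{Curvature problems}, International Press, 2006.

\bibitem{G4} C.~Gerhardt, \emph{A general existence proof for non-linear elliptic equations in semi-Riemannian spaces}, arXiv:0709.3123.

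\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GLL} P.~Guan, J.~Li and Y.~Y.~Li, \emph{Hypersurfaces of prescribed curvature measure}, Duke Math. J. \textbf{161} (2012), 1927--1942.

\bibitem{GQ} P.~Guan and G.~Qiu, \emph{Interior $C^2$ regularity of convex solutions to prescribing scalar curvature equations}, Duke Math. J. \textbf{168} (2019), 1641--1663.

\bibitem{GRW} P.~Guan, C.~Ren and Z.~Wang, \emph{Global $C^2$-estimates for convex solutions of curvature equations}, Comm. Pure Appl. Math. \textbf{68} (2015), 1287--1325.

\bibitem{HS} G.~Huisken and C.~Sinestrari, \emph{Convexity estimates for mean curvature flow and singularities of mean convex surfaces}, Acta Math. \textbf{183} (1999), 45--70.

\bibitem{Ko} N.~J.~Korevaar, \emph{A priori interior gradient bounds for solutions to elliptic Weingarten equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{4} (1987), 405--421.

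\bibitem{Li} Y.~Y.~Li, \emph{Degree theory for second order nonlinear elliptic operators and its applications}, Comm. Partial Differential Equations \textbf{14} (1989), 1541--1578.

\bibitem{LT} M.~Lin and N.~S.~Trudinger, \emph{On some inequalities for elementary symmetric functions}, Bull. Austral. Math. Soc. \textbf{50} (1994), 317--326.

\bibitem{P} A.~V.~Pogorelov, \emph{The Minkowski multidimensional problem}, Winston, 1978.

\bibitem{Q} G.~Qiu, \emph{Interior Hessian estimates for $\sigma_2$ equations in dimension three}, Front. Math. \textbf{19} (2024).

\bibitem{QY} G.~Qiu and J.~Yan, \emph{Interior curvature estimates for the graphical scalar curvature equation in all dimensions}, arXiv:2609.02581.

\bibitem{RW1} C.~Ren and Z.~Wang, \emph{On the curvature estimates for Hessian equations}, Amer. J. Math. \textbf{141} (2019), 1281--1315.

\bibitem{RW2} C.~Ren and Z.~Wang, \emph{The global curvature estimate for the $n-2$ Hessian equation}, Calc. Var. Partial Differential Equations \textbf{62} (2023).

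\bibitem{SY} R.~Shankar and Y.~Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. (2) \textbf{201} (2025).

\bibitem{U} J.~Urbas, \emph{On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations}, Indiana Univ. Math. J. \textbf{39} (1990), 355--382.

\bibitem{Yan} J.~Yan, \emph{Global curvature estimates for $\sigma_k$ curvature equations with $k\ge n/2$}, arXiv:2608.25665.

\bibitem{Yang} F.~Yang, \emph{Global curvature estimates for $k$-convex hypersurfaces}, arXiv:2609.15858.

\end{thebibliography}

\end{document}
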